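\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Finitely presented groups with fixed point properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that Thompson's group $V$ acts on a finite-dimensional paracompact space $X$ with finite mod-$p$ Betti numbers. We prove that the fixed point set has the same mod-$p$ cohomology as $X$. The same holds for the Brin--Thompson groups, which gives simple Kazhdan examples of type $F_\infty$, and every recursively presented group embeds in a finitely presented Kazhdan group with this property. We also construct a non-trivial finitely presented torsion-free group whose cellular actions on finite-dimensional mod-$p$ acyclic complexes all have mod-$p$ acyclic fixed point sets.
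\end{abstract}

\maketitle

\section{Introduction}

We prove two fixed point theorems for finitely presented groups. Both come from applying a Helly-type lemma to a group that is generated by small copies of itself.

For a prime $p$, let $\X_p$ be the class of paracompact Hausdorff spaces of finite covering dimension whose total mod-$p$ \v Cech cohomology is finite-dimensional. We say that a group $G$ has \emph{property} (Sm) if, for every prime $p$ and every action of $G$ by homeomorphisms on a space $X\in\X_p$, the restriction map
\[
H^*(X;\F_p)\longrightarrow H^*(X^G;\F_p)
\]
is an isomorphism. In particular, $X^G$ is non-empty if $X$ is, and mod-$p$ acyclic if $X$ is. Property (Sm) passes to quotients.

Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\c atkowski \cite{ABJLMS} constructed infinite finitely generated groups that satisfy this conclusion whenever $X$ is mod-$p$ acyclic. (Paracompactness is implicit there, in the appeal to Smith theory.) Their groups can be chosen to be simple, to have Kazhdan's property (T), and to contain a given countable group. They point out that they know no finitely presented example.

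\begin{thm}\label{thm:main}\
\begin{itemize}
\item[(i)] Thompson's group $V$ and all the Brin--Thompson groups $nV$ have property {\rm(Sm)}. In particular, there is an infinite simple group of type $F_\infty$ with both {\rm(Sm)} and {\rm(T)}.
\item[(ii)] Every countable recursively presented group embeds in a finitely presented group with both {\rm(Sm)} and {\rm(T)}.
\end{itemize}
\end{thm}

Neither finiteness condition on $X$ can be dropped, since $G$ acts freely on $EG$ and on the discrete space $G$. For finitely generated groups, the hypothesis in (ii) is necessary.

\begin{corollary}
Every action of $V$ by homeomorphisms on a non-empty compact manifold, finite CW-complex, finite-dimensional contractible CW-complex or finite-dimensional {\rm CAT(0)} space has a global fixed point.
\end{corollary}

Genevois \cite{Gen} had proved this for isometric actions on finite-dimensional CAT(0) cube complexes, and Kato \cite{Kato} for semi-simple actions on finite-dimensional complete CAT(0) spaces.

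Theorem~\ref{thm:main} depends on torsion. The first torsion-free groups that fix a point in every finite-dimensional contractible $G$-CW-complex are due to Fournier-Facio and Sun \cite{FFS}. Petrosyan \cite{Pet} extended their result to complexes with finite rational Betti numbers. Those groups are infinitely presented Tarski monsters. Our second theorem provides a finitely presented torsion-free example. As usual, cell stabilizers in a $G$-CW-complex fix their cells pointwise.

\begin{thm}\label{thm:tf}
There is a finitely presented torsion-free group $G$ such that, for every prime $p$ and every finite-dimensional mod-$p$ acyclic $G$-CW-complex $X$, the fixed point set $X^G$ is mod-$p$ acyclic. The group $G$ contains every countable recursively presented torsion-free group.
\end{thm}

We deduce Theorem~\ref{thm:main} from a template. Let $\Omega=\{0,1\}^{\mathbb N}$ and let $[\alpha]$ be the set of sequences with prefix $\alpha$. For $A\subset\Omega$ clopen, let $V(A)$ be the subgroup of $V$ supported in $A$. Fix $v_0\in V$ with $v_0[0]=[10]$.

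\medskip
\noindent\emph{Template {\bf V}.} Suppose that $G$ is generated by a copy of $V$ and a finitely generated perfect subgroup $H$, and that $H$ commutes with $V([1])$ and with $v_0Hv_0^{-1}$. Then $G$ has property (Sm).
\medskip

The strategy is as follows. Helly's theorem applies to a group generated by many subgroups, provided that the proper subfamilies generate groups whose fixed point sets are understood. In \cite{ABJLMS} these are finite $p$-groups. Here they are copies of the whole group, so the argument threatens to be circular. In Section~\ref{sec:smith} we show that it suffices to \emph{enclose} them in a monotone family of well-behaved subgroups. The enclosing subgroups are wreath products, which we treat in Section~\ref{sec:wreath}. Section~\ref{sec:V} proves the template and Theorem~\ref{thm:main}. In Section~\ref{sec:tf} we replace permutations by braids, and absorb the resulting Dehn twists into recursively presented versions of the groups of \cite{FFS}.

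The use of Helly's theorem for fixed points goes back to Barnhill, Bridson and Farb (see \cite{Bri,Farb}), and its combination with Smith theory to \cite{ABJLMS}. Commuting conjugates play a related role in \cite{Bri}. Chatterji and Kassabov \cite{CK} constructed finitely presented Kazhdan groups with no non-trivial action on certain locally finite spaces. We obtain property (T) in Theorem~\ref{thm:main}(ii) in the same way as they do.

Some questions remain open. Theorem~\ref{thm:tf} covers only cellular actions, and neither theorem covers rational coefficients, so the result of \cite{Pet} is not subsumed. We do not obtain periodic examples. Nor do we know whether the group in Theorem~\ref{thm:main}(ii) can be made simple when the given group is finitely generated with solvable word problem. That would refine the recently announced proof of the Boone--Higman conjecture \cite{OAI}.

\section{Smith theory and a Helly lemma}\label{sec:smith}

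Fix a prime $p$. Spaces are paracompact and Hausdorff, and cohomology has coefficients in $\F_p$. \v Cech cohomology then agrees with sheaf cohomology, and the cohomology of any sheaf vanishes above the covering dimension. Given an action on $X$, we call a subgroup $S$ \emph{neutral} if $H^*(X)\to H^*(X^S)$ is an isomorphism. Conjugates of neutral subgroups are neutral.

\begin{lemma}\label{lem:helly}
Let $G$ act on a space $X$ of dimension at most $d$, and let $n\ge d+2$. Suppose that neutral subgroups $S_I$ are given for $\emptyset\ne I\subsetneq[n]=\{1,\dots,n\}$, that $S_I\le S_J$ whenever $I\subset J$, and that the groups $S_{\{i\}}$ generate $G$. Then $G$ is neutral.
\end{lemma}

\begin{proof}
Let $Z=(Z_I)_{I\subset[n]}$ be a decreasing family of closed subsets of $X$. Let $\cK(Z)$ be the complex of sheaves on $X$ whose term in degree $j$ is $\bigoplus_{|I|=j}(\F_p)_{Z_I}$, with the alternating sum of restrictions as differential.

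Put $A=X^G$. We use three families $Z'\supset Z\supset Z''$, each equal to $X$ at $I=\emptyset$ and to $A$ at $I=[n]$. For the other sets $I$,
\[
Z'_I=X,\qquad Z_I=\bigcap_{i\in I}X^{S_{\{i\}}},\qquad Z''_I=X^{S_I}.
\]
By hypothesis, the composite $\cK(Z')\to\cK(Z)\to\cK(Z'')$ induces an isomorphism on the cohomology of each term, and so on hypercohomology. Hence $\mathbb H^*(\cK(Z'))$ embeds in $\mathbb H^*(\cK(Z))$.

The formula for $Z_I$ also holds for $I=[n]$. Thus the stalk of $\cK(Z)$ at $x$ is the augmented cochain complex of the simplex on $\{i:x\in Z_{\{i\}}\}$. So $\cK(Z)$ is quasi-isomorphic to a sheaf in degree $0$, and $\mathbb H^j(\cK(Z))=0$ for $j>d$.

The complex $\cK(Z')$ is the quotient of the exact complex associated to the constant family $X$ by the sheaf $(\F_p)_{X\setminus A}$ placed in degree $n$. Hence $H^i(X,A)\cong\mathbb H^{i+n-1}(\cK(Z'))$. This vanishes for all $i\geq0$, because $n-1>d$.
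\end{proof}

For $X\in\X_p$, put $b_i(X)=\dim H^i(X)$ and $\beta(X)=\sum_i(i+1)b_i(X)$.

\begin{lemma}\label{lem:beta}
Let $P\le P'$ be finite $p$-groups acting on $X\in\X_p$. Then $X^P\in\X_p$ and $\beta(X^{P'})\le\beta(X^P)$, with equality if and only if $H^*(X^P)\to H^*(X^{P'})$ is an isomorphism. In particular, subgroups of neutral finite $p$-groups are neutral.
\end{lemma}

\begin{proof}
Using subnormal series, we may assume that $P=1$ and $|P'|=p$. The Smith inequalities \cite[III.7]{Bre} say that
\[
\dim H^j_\rho(X)+\sum_{i\ge j}b_i(X^{P'})\le\sum_{i\ge j}b_i(X)\qquad(j\geq0),
\]
where $H^*_\rho$ is either of the two special cohomologies. Sum over $j$. If equality holds, all the special groups vanish, and the Smith exact sequence shows that restriction is an isomorphism. The converse is clear.
\end{proof}

The next argument adapts the classical rank bounds of Heller and of Mann and Su \cite{MS}.

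\begin{lemma}\label{lem:rank}
Let $E\cong(\Z/p)^m$ act on $Y\in\X_p$, with $\dim Y\le d$ and $\beta(Y)\le B$. Suppose that $\beta(Y)>\beta(Y^E)$ and that $\beta(Y^C)=\beta(Y^E)$ for all $1\ne C\le E$. Then $m\le4B^2+2B(d+1)$.
\end{lemma}

\begin{proof}
Let $Y'$ be the union of the sets $Y^C$ for $C\neq1$. This family is closed under intersection, so Lemma~\ref{lem:beta} and a Mayer--Vietoris induction give $H^*(Y',Y^E)=0$. Hence $H^*(Y,Y')\cong H^*(Y,Y^E)$ is non-zero, of dimension $b\le2B$. The kernel $E_0$ of the action of $E$ on this vector space has rank $m_0\ge m-b^2$. We may assume that $m_0\geq1$.

Since $E_0$ acts freely off $Y'$, the Borel cohomology $H^*_{E_0}(Y,Y')$ equals $H^*(Y/E_0,Y'/E_0)$, and so vanishes above degree $d$ \cite[\S1 and Appendix A]{Qui}. It is the limit of a spectral sequence with second page $H^s(E_0)\otimes H^t(Y,Y')$. No non-zero differential leaves the lowest non-zero row. So the entry of that row with $s=d+1$ is killed by differentials from columns $s\le d$. Writing $h_s=\dim H^s(E_0)=\binom{m_0+s-1}{s}$, we get $h_{d+1}\le bh_d$. That is, $m_0+d\le b(d+1)$.
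\end{proof}

\begin{lemma}\label{lem:affine}
Given $d$ and $B\geq1$, there is $k\geq1$ with the following property. If $E=\F_p^k$ and $E\rtimes\GL(E)$ acts on $Y\in\X_p$, with $\dim Y\le d$ and $\beta(Y)\le B$, then every subgroup of order $p$ in $E$ is neutral.
\end{lemma}

\begin{proof}
Put $L=4B^2+2B(d+1)+1$ and $k=BL$. All subgroups $E_r\le E$ of rank $r$ are conjugate, so $\beta_r=\beta(Y^{E_r})$ depends only on $r$. The sequence $\beta_0\ge\dots\ge\beta_k$ drops at most $B$ times. If $\beta_0>\beta_1$, there is therefore an $r$ with $\beta_r>\beta_{r+1}=\dots=\beta_{r+L}$. Choosing $E_r\le E_{r+L}$, the action of $E_{r+L}/E_r$ on $Y^{E_r}$ contradicts Lemma~\ref{lem:rank}.
\end{proof}

\section{Wreath products generated by finite $p$-groups}\label{sec:wreath}

Let $q$ be a power of $p$, let $n\ge2$, and put $W=(\Z/q)^n$. Let $a_j$ be the permutation of $W$ that adds $1$ to the coordinate $w_j$ if $w_{j+1}=\dots=w_n=0$, and fixes all other points. The group $P(q,n)=\la a_1,\dots,a_n\ra$ is the $n$-fold iterated wreath product of $\Z/q$. It is a transitive $p$-group.

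\begin{proposition}\label{prop:wreath}
Let $H$ be a perfect group with $r\geq1$ generators, let $q>r+1$, and put $P=P(q,n)$. Then $H\wr P=H^W\rtimes P$ is generated by $n$ subgroups, any $n-1$ of which lie in a common conjugate of $P$.
\end{proposition}

\begin{proof}
Let $h_1,\dots,h_r$ generate $H$. For $1\le i\le r$, put $c_i=a_n^i\cdots a_2^i$ and $b_i=c_ia_1c_i^{-1}$. Then $c_i(x,0,\dots,0)=(x,i,\dots,i)$, so $b_i$ is a $q$-cycle on $O_i=\{(x,i,\dots,i):x\in\Z/q\}$.

For $2\le j\le n$, define $f_j\in H^W$ by $f_j(w)=h_i$ if $(w_1,\dots,w_j)=(0,i,\dots,i)$ with $1\le i\le r$, and $f_j(w)=1$ otherwise. All the $f_j$ agree on each $O_i$, so $b_i'=f_jb_if_j^{-1}$ is independent of $j$. Moreover, $f_j$ commutes with $a_k$ for $k\ne j$. Indeed, if $k>j$ then $a_k$ does not change the first $j$ coordinates. If $k<j$ then $a_k$ only moves points with $w_j=0$, where $f_j$ is trivial.

Set
\[
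A_1=\la b_1',\dots,b_r'\ra,\qquad A_2=\la a_1,a_2\ra,\qquad A_j=\la a_j\ra\quad(3\le j\le n).
\]
The subgroups other than $A_1$ generate $P$. For $j\ge2$, the subgroups other than $A_j$ lie in $f_jPf_j^{-1}$.

Let $S=\la A_1,\dots,A_n\ra$. It contains $x_i=c_i^{-1}b_i'b_i^{-1}c_i\in H^W$. This element takes the value $h_i$ at $(0,0,\dots,0)$, the value $h_i^{-1}$ at $(1,0,\dots,0)$, and is trivial elsewhere. The groups $\la x_1,\dots,x_r\ra$ and $a_1^{-1}\la x_1,\dots,x_r\ra a_1$ both project onto the factor of $H^W$ at the origin. Since $q\ge3$, their supports meet only there. Taking commutators shows that $S$ contains that factor, because $H$ is perfect. Hence $S=H\wr P$.
\end{proof}

Lemmas~\ref{lem:helly} and~\ref{lem:beta} now give the following.

\begin{corollary}\label{cor:wreath}
Let $H\wr P$ be as above, acting on $X\in\X_p$ with $\dim X\le n-2$. If $P$ is neutral, then so is $H\wr P$.
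\end{corollary}

If $X$ is mod-$p$ acyclic, then $P$ is always neutral \cite[III.7.11]{Bre}.

\section{Finitely presented groups that must fix a point}\label{sec:V}

A \emph{$V$-map} is a bijection between clopen subsets of $\Omega$ given by finitely many prefix replacements. We use the following standard facts \cite{CFP}. The group $V$ is finitely presented and simple. Any two non-empty clopen sets are related by a $V$-map, so $V(A)\cong V$ for $A\neq\emptyset$. A $V$-map between proper clopen subsets of $A$ extends to an element of $V(A)$.

A \emph{swap} is an involution that exchanges two disjoint clopen sets and fixes everything else. The swaps generate $V$, by simplicity. It follows that
\begin{equation}\label{eq:frag}
V(A\cup B)=\la V(A),V(B)\ra\qquad\text{if }A\cap B\ne\emptyset.
\end{equation}
Indeed, each swap is a product of swaps of small sets, and a small subset of $A\setminus B$ can be exchanged with one of $B\setminus A$ by passing through $A\cap B$.

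\subsection{Finite $p$-subgroups of $V$}

For a finite set $W$, a \emph{$W$-frame} is an injection $W\times\Omega\to\Omega$ that is not onto and is a $V$-map on each \emph{sheet} $\{w\}\times\Omega$. A frame embeds $\Sym(W)$ in $V$, by permuting the sheets. Any two $W$-frames differ by an element of $V$.

\begin{proposition}\label{prop:neutral}
Let $V$ act on $X\in\X_p$. Every $p$-subgroup of $\Sym(W)$, embedded by a frame, is neutral.
\end{proposition}

\begin{proof}
By adding sheets and using Lemma~\ref{lem:beta}, we reduce to the Sylow subgroup $P_m$ of $\Sym(W_m)$, where $|W_m|=p^m$. We induct on $m$, for all actions simultaneously. The case $m=0$ is trivial. Since frames are conjugate, it suffices at each step to treat one frame.

Choose $E=\F_p^k$ as in Lemma~\ref{lem:affine}, for bounds on $\dim X$ and $\beta(X)$, and choose a $(W_m\times E)$-frame. Let $N=P_m^E\le\Sym(W_m\times E)$. There are disjoint clopen sets $A_e$, for $e\in E$, with $A_e$ properly containing the sheets indexed by $W_m\times\{e\}$. The group $V(A_e)\cong V$ acts on the fixed point set of any product of the other factors of $N$. Applying the inductive hypothesis to one factor at a time, we find that $N$ is neutral.

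The group $E\rtimes\GL(E)$ permutes the second coordinate of $W_m\times E$ and normalizes $N$, so it acts on $X^N$. Write $E=C\oplus E'$ with $|C|=p$. By Lemma~\ref{lem:affine}, $N\rtimes C$ is neutral. This group contains $P_{m+1}=P_m\wr C$, acting on $(W_m\times C)\times E'$ through the first factor. So this copy of $P_{m+1}$ is neutral. It comes from a $(W_m\times C)$-frame, as one sees by identifying $E'\times\Omega$ with $\Omega$ by a prefix code.
\end{proof}

\subsection{Proof of Template {\bf V}}

Let $G$ and $H$ be as in the template. For a non-empty clopen set $A$, define
\[
G(A)=\la V(A),\ vHv^{-1}:v\in V,\ v[0]\subsetneq A\ra .
\]
These groups increase with $A$, and satisfy $G(\Omega)=G$ and $vG(A)v^{-1}=G(vA)$. They have three further properties.

\smallskip
(a) \emph{$G(A)$ is finitely generated and perfect.} Since $H$ commutes with $V([1])$, the group $vHv^{-1}$ depends only on the restriction of $v$ to $[0]$. So all the conjugates of $H$ in the definition are conjugate under $V(A)$.

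(b) \emph{If $A\cap B=\emptyset$, then $G(A)$ and $G(B)$ commute.} If $v[0]\subset A$, then $v^{-1}V(B)v\le V([1])$, so $V(B)$ commutes with $vHv^{-1}$. The same holds with $A$ and $B$ exchanged. If $v[0]\subsetneq A$ and $v'[0]\subsetneq B$, then $v^{-1}v'$ maps $[0]$ to a proper subset of $[1]$. It therefore lies in $V([1])v_0V([1])$, and so $vHv^{-1}$ commutes with $v'Hv'^{-1}$.

(c) \emph{If $A\cap B\ne\emptyset$, then $G(A\cup B)=\la G(A),G(B)\ra$.} This follows from \eqref{eq:frag} and the proof of (a).
\smallskip

Let $G$ act on $X\in\X_p$, and put $n=\max(\dim X,0)+2$.

\begin{lemma}\label{lem:between}
If $\emptyset\neq A\subsetneq B$ are clopen, there is a neutral subgroup $S$ with $G(A)\le S\le G(B)$.
\end{lemma}

\begin{proof}
Choose $q$, $W$ and $P$ as in Proposition~\ref{prop:wreath} for the group $G(A)$. Choose a $W$-frame with image in $B$ that has $A$ as a sheet. By (b), the conjugates of $G(A)$ on different sheets commute, and the stabilizer in $P$ of the sheet $A$ centralizes $G(A)$. This defines a homomorphism $G(A)\wr P\to G(B)$. Its image is neutral, by Proposition~\ref{prop:neutral} and Corollary~\ref{cor:wreath}.
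\end{proof}

Partition $\Omega$ into non-empty clopen sets $B_1,\dots,B_n$, and write $B_I=\bigcup_{i\in I}B_i$. Choose clopen sets $D_1\subset\dots\subset D_n$ such that, for every $i$,
\[
\emptyset\ne B_i\cap D_1\subsetneq\dots\subsetneq B_i\cap D_n .
\]
For $\emptyset\ne I\subsetneq[n]$, Lemma~\ref{lem:between} provides a neutral subgroup $S_I$ with
\[
G(B_I\cup D_{|I|})\le S_I\le G(B_I\cup D_{|I|+1}).
\]
Then $S_I\le S_J$ whenever $I\subsetneq J$, and the groups $S_{\{i\}}$ generate $G$ by (c). By Lemma~\ref{lem:helly}, $G$ is neutral. \qed

\subsection{Proof of Theorem \ref{thm:main}}

(i) Let $G=nV$, acting on $\Omega\times Z$ with $Z=\Omega^{n-1}$, and let $V$ act on the first coordinate. The group $G$ is simple \cite{Brin} and of type $F_\infty$ \cite{FMWZ}, and it contains every homeomorphism that agrees locally with its elements. Let $H$ be the subgroup supported in $[0]\times Z$. Adding the prefix $0$ to the first coordinate conjugates $G$ onto $H$, so $H$ is finitely generated and perfect. The commutation conditions hold because the supports are disjoint.

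By simplicity, $G$ is generated by the swaps that it contains. Each of these is a product of swaps in $G$ whose supports do not project onto $\Omega$, and such a swap is conjugate into $H$ by an element of $V$. Hence $G=\la V,H\ra$, and the template applies. Finally, $nV$ has property (T) for large $n$, by a theorem of Sauer and Schesler \cite{SS}.

The proof of (Sm) applies equally to every finitely generated twisted Brin--Thompson group of \cite{BZ}.

\smallskip
(ii) By Higman's embedding theorem and \cite{BDM}, we may assume that the given group $C$ is finitely presented and perfect. Consider the $\F_2$-vector space with basis $\Omega\times C$. Let $R$ be the ring of operators generated by the left translations of $C$ and by $s_0,s_1,s_0^*,s_1^*$. Here $s_i$ adds the prefix $i$, and $s_i^*$ deletes it, killing the basis vectors without that prefix. The group $V$ acts on the basis, by elements of $R$.

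The partition of $\Omega$ into $[000],[001],[01],[1]$ identifies $R$ with $M_4(R)$. The group $\Lambda=\EL_4(R)$ has property (T), since $R$ is a finitely generated ring \cite{EJ}. Let $H_0=\EL_3(R)\le\Lambda$ be the upper left corner. It is finitely generated and perfect, and contains $\{\mathrm{diag}(c,1,1):c\in C\}$ by Whitehead's lemma. It preserves the span of $[0]\times C$ and fixes $[1]\times C$, so it commutes with $V([1])$ and with $v_0H_0v_0^{-1}$.

The prefix replacement swap of two sets $[\alpha]$ and $[\alpha']$ lying in different parts $i$ and $j$ equals $e_{ij}(a)e_{ji}(a^*)e_{ij}(a)$. Here $a$ and $a^*$ are the corresponding mutually inverse partial prefix replacements. These swaps generate $V$, so $V\le\Lambda$. As $V$ contains the permutation matrices, $\Lambda=\la V,H_0\ra$.

Choose a finitely presented perfect group $H_1$ that maps onto $H_0$, and put $H=C*H_1$. The group
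\[
G=\la V,H\mid [H,V([1])]=[H,v_0Hv_0^{-1}]=1\ra
\]
is finitely presented and has (Sm). It maps onto $\Lambda$, injectively on $C$. Shalom \cite[Theorem 6.7]{Sha} proved that, in any presentation of a Kazhdan group on finitely many generators, some finite set of the relators already defines a Kazhdan group. So $G\to\Lambda$ factors through a finitely presented Kazhdan quotient of $G$. This quotient has (Sm) and contains $C$. \qed

\section{A torsion-free example}\label{sec:tf}

Call a group $S$ \emph{$d$-good} (for the prime $p$) if $X^S$ is mod-$p$ acyclic for every mod-$p$ acyclic $S$-CW-complex $X$ of dimension at most $d$. This property passes to quotients and extensions.

\subsection{Recursively presented $d$-good groups}

We need the following result of Fournier-Facio and Sun. It is the hyperbolic case of the small cancellation theorem of \cite[\S3]{FFS}, combined with \cite[Lemma 2.1]{FFS}.

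\begin{thm}\label{thm:FFS}
Let $L$ be a torsion-free hyperbolic group, and let $a,b\in L$ be non-commuting elements. Then $L$ has a torsion-free hyperbolic quotient $\bar L$, generated by the images of $a$ and $b$, such that $H_j(L;\Z)\to H_j(\bar L;\Z)$ is an isomorphism for $j\ge3$ and $H^2(\bar L;\Z)\to H^2(L;\Z)$ is onto.
\end{thm}

The next lemma is an effective version of their construction, with a centre added.

\begin{lemma}\label{lem:seed}
There are finitely generated perfect groups $K_d$, for $d\geq0$, with presentations that are recursively enumerable uniformly in $d$, such that $K_d$ is $d$-good for every $p$. Each $K_d$ has a central generator $z$ of infinite order, and $K_d/\la z\ra$ is torsion-free.
\end{lemma}

Here ``central generator'' means a central element belonging to the generating set.

\begin{proof}
Put $m=d+3$. Let $L_0$ be a torsion-free hyperbolic group with $H_m(L_0;\Z)=\Z$ and no homology above degree $m$, and let $e_0\in H^2(L_0;\Z)$ take the value $1$ on some integral class. For example, take the free product of the fundamental groups of closed orientable hyperbolic manifolds of dimensions $2$ and $m$.

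Enumerate the pairs $(a_i,b_i)$ of words in the generators of $L_0$. If $a_i$ and $b_i$ commute in $L_{i-1}$, put $(L_i,e_i)=(L_{i-1},e_{i-1})$. Otherwise let $L_i$ be a quotient as in Theorem~\ref{thm:FFS}, and choose $e_i\in H^2(L_i;\Z)$ pulling back to $e_{i-1}$.

All these choices can be made by exhaustive search. Papasoglu's algorithm \cite{Pap} halts on presentations of hyperbolic groups and returns a hyperbolicity constant. From this one solves the word problem, decides torsion-freeness, and computes homology, cohomology and induced maps using the Rips complex. The condition that $a_i$ and $b_i$ generate is recursively enumerable.

Represent $e_i$ by a cocycle that assigns an integer $n_r$ to each relator $r$ of $L_i$. After changing it by a coboundary, we may assume that it extends the previous cocycle. The relations $r=z^{n_r}$, with $z$ central, present the central extension of $L_i$ with class $e_i$. Let $K=K_d$ be the direct limit of these extensions, and let $M=K/\la z\ra=\varinjlim L_i$.

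The group $M$ is torsion-free, $H_m(M;\Z)=\Z$, and the higher homology vanishes. Any two elements of $M$ generate either $M$ or a cyclic group, so proper subgroups are locally cyclic. Since $M$ is finitely generated and not virtually cyclic, it has no non-trivial finite quotient, and is therefore perfect. The choice of $e_0$ gives $z\in[K,K]$, so $K$ is perfect too. Thus no proper subgroup of $K$ maps onto $M$. Every proper subgroup of $K$ is therefore locally a subgroup of $\Z^2$, and has no homology above degree $2$. The Gysin sequence gives $H_{m+1}(K;\Z)=\Z$.

Now take coefficients in $\F_p$. Let $X$ be an acyclic $K$-CW-complex of dimension at most $d$. Cells outside $X^K$ have proper stabilizers, so $H_j^K(X,X^K)=0$ for $j>d+2$. Hence the projection
\[
H_*(K)\otimes H_*(X^K)=H^K_*(X^K)\longrightarrow H^K_*(X)=H_*(K)
\]
is an isomorphism in degrees greater than $d+2$. As $H_{m+1}(K)\ne0$, degree $m+1$ shows that $X^K\ne\emptyset$, and degree $m+1+i$ shows that $\widetilde H_i(X^K)=0$.
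\end{proof}

Let $C$ be a finitely presented torsion-free group that contains all countable recursively presented torsion-free groups \cite[Theorem 3.9]{Chi}.

\begin{lemma}\label{lem:U}
There is a finitely presented perfect group $U$ with a central element $z$ of infinite order, such that $U/\la z\ra$ is torsion-free and $U$ contains $C$ and every $K_d$, with the same element $z$.
\end{lemma}

\begin{proof}
We adapt the classical embedding constructions \cite[Ch.~IV]{LS}. At each stage $z$ remains central. The quotient by $\la z\ra$ is an amalgam or HNN extension of torsion-free groups, and so remains torsion-free.

Amalgamate $C\times\la z\ra$ and all the $K_d$ over $\la z\ra$. The result is recursively presented, with generators $g_0=1,g_1,g_2,\dots$. Amalgamate it over $\la z\ra$ with $\la a,b\ra\times\la z\ra$, where $\la a,b\ra$ is free. Then add a stable letter that commutes with $z$ and conjugates $b^{-i}ab^i$ to $g_ia^{-i}ba^i$ for all $i\geq0$. This gives a finitely generated, recursively presented group $K$.

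Next we use Higman's rope trick. Write $K=\Phi/N$ with $\Phi$ free of finite rank. The double $D=\Phi*_N\Phi'$ is recursively presented and torsion-free, so it embeds in a new copy $C'$ of $C$. Let $\psi:D\to K$ be the quotient map on $\Phi$ and trivial on $\Phi'$. Form the HNN extension $U_1$ of $K\times C'$ with
\[
t(z^k,y)t^{-1}=(z^k\psi(y),y)\qquad(k\in\Z,\ y\in D).
\]
Finitely many relations suffice to say that $z$ is central, to present $C'$, to make the generators of $K$ commute with $C'$, and to give the action of $t$ on generators of $D$. The relators $r\in N$ of $K$ follow from these: the two copies of $r$ are equal in $C'$, and one conjugates this equation by $t$. So $U_1$ is finitely presented.

Finally, let $U_1$ be generated by $z$ and $u_1,\dots,u_l\notin\la z\ra$. Let $J$ be Higman's four-generator group, which is finitely presented, perfect and torsion-free. For each $i$, amalgamate with a copy of $J\times\la z\ra$ along $\la u_i\ra\times\la z\ra$, identifying $u_i$ with a non-trivial element of $J$. The result $U$ is generated by $K_0$ and copies of $J$, so it is perfect.
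\end{proof}

\subsection{The ribbon Thompson group}

Glue pairs of pants along the rooted binary tree to obtain a surface $\Sigma$, which is a disc minus a Cantor set. Let $\Gamma$ be the group of isotopy classes of homeomorphisms of $\Sigma$ that fix $\partial\Sigma$ pointwise and, outside a compact set, carry branches to branches by the standard identifications. This is the oriented ribbon Thompson group, and it is of type $F_\infty$ \cite{SW1,SW2}.

The group $\Gamma$ maps onto $V$ and contains Thompson's group $F$. Each element is the product of an element of $F$ and a framed braid on the leaves of a finite tree, which may be taken arbitrarily fine. The framed braids on $k$ leaves form the torsion-free group $\Z^k\rtimes B_k$. An element of finite order would permute the leaves of a sufficiently fine tree, and so lie in such a group. Hence $\Gamma$ is torsion-free. The group $F$ and the braids with zero framing generate the braided Thompson group. This subgroup is perfect, since its proper normal subgroups map trivially to $V$ \cite{Zar}.

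By an \emph{interval} we mean a non-degenerate subinterval $I\subset[0,1]$ with dyadic endpoints. It determines a clopen set of ends of $\Sigma$ and a round curve $c_I$ enclosing them. Let $\Gamma(I)\cong\Gamma$ be the subgroup supported inside $c_I$.

Let $\cC$ be the graph whose vertices are the isotopy classes of simple closed curves enclosing a non-empty proper set of ends. Distinct classes are adjacent if they have disjoint representatives. Let $T_c\in\Gamma$ be the Dehn twist about $c$.

\begin{lemma}\label{lem:gamma}\
\begin{itemize}
\item[(1)] $\Gamma$ acts on $\cC$ with one orbit of vertices, finitely many orbits of edges, and finitely generated vertex stabilizers.
\item[(2)] If intervals $I_1,\dots,I_n$ cover $[0,1]$ and consecutive ones overlap in an interval, then the groups $\Gamma(I_j)$ generate $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Any curve, or pair of disjoint curves, lies in the compact subsurface of a finite tree, and a braid makes it round. A single curve can be made to enclose the first few leaves. The statements about orbits now follow from the action of $F$ on intervals.

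Let $g$ stabilize $c=c_{[0,1/2]}$, and put $\Gamma_0=\Gamma([0,1/2])$ and $\Gamma_1=\Gamma([1/2,1])$. After multiplying by an element of $\Gamma_0\Gamma_1$, we may assume that $g$ is a pure framed braid on a fine tree. It is then the product of an element of $\Gamma_0$ and a pure mapping class of the holed disc outside $c$. The latter is a product of twists about holes and about the standard curves enclosing two holes. Each such twist lies in $\Gamma_0$ or $\Gamma_1$, or is conjugate under $\Gamma_1$ to the twist about $c_{[0,3/4]}$. So this twist, $\Gamma_0$ and $\Gamma_1$ generate the stabilizer.

(2) The subgroups of $F$ supported in the $I_j$ generate $F$. The framed braid group of a fine tree is generated by twists about leaves and half twists of adjacent leaves. Each of these lies in some $\Gamma(I_j)$.
\end{proof}

\subsection{The construction}

For each vertex $c$ of $\cC$, take a copy $U_c=\{u_c:u\in U\}$ of $U$. Let $G$ be generated by $\Gamma$ and the groups $U_c$, subject to the relations
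\[
gu_cg^{-1}=u_{gc}\quad(g\in\Gamma),\qquad [U_c,U_{c'}]=1\quad(c,c'\text{ adjacent}),\qquad z_c=T_c .
\]
By Lemma~\ref{lem:gamma}(1), $G$ is finitely presented.

\begin{lemma}\label{lem:torsionfree}
The group $G$ is torsion-free and contains $U$.
\end{lemma}

\begin{proof}
Put $Q=U/\la z\ra$, write $u\mapsto\bar u$ for the projection, and choose a set-theoretic section $s:Q\to U$ with $s(1)=1$. Let $\Pi$ be the graph product over $\cC$ of copies $Q_c$ of $Q$. Given $\pi\in\Pi$, replace each syllable $x_c$ of a reduced word for $\pi$ by $s(x)_c$. Reduced words differ only by commutations, so this defines an element $\tilde\pi\in G$.

Given a vertex $e$, write $\pi=\pi'x_e$, where $\pi'$ is the shortest element of $\pi Q_e$. Let $g\in\Gamma$ and $u\in U$, suppose that $e=gc$, and define $k$ by $s(x)u=s(x\bar u)z^k$. Then in $G$,
\begin{equation}\label{eq:nf}
\tilde\pi g\cdot u_c=\widetilde{\pi\bar u_e}\;T_e^kg .
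\end{equation}
Hence every element of $G$ has the form $\tilde\pi g$.

To prove uniqueness, we define a right action on $\Pi\times\Gamma$ by
\[
(\pi,g)\cdot h=(\pi,gh)\quad(h\in\Gamma),\qquad(\pi,g)\cdot u_c=(\pi\bar u_e,T_e^kg),
\]
with $e$ and $k$ as above. The second formula is an action of $U_c$, because $T_e$ fixes $e$. The conjugation relations are immediate, and $z_c$ acts as $T_c$ does because $T_eg=gT_c$. If $e$ and $e'$ are adjacent, then $T_e$ fixes $e'$ and commutes with $T_{e'}$, and right multiplication by $Q_{e'}$ does not change the syllable $x_e$. This gives the commutation relations. So $G$ acts, and $(1,1)\cdot\tilde\pi g=(\pi,g)$. Thus the normal form is unique. In particular, $\Gamma$ and $U_c$ embed in $G$, and $G/\Gamma$ is identified with $\Pi$.

For a finite clique $\sigma$ of $\cC$, let $U_\sigma\le G$ and $\Pi_\sigma\cong Q^\sigma$ be the subgroups generated by the corresponding vertex groups. By \eqref{eq:nf}, the $G$-translates of the sets $U_\sigma\Gamma/\Gamma$ are exactly the cosets $\pi\Pi_\sigma$. So $G$ acts on the poset of these cosets. Its cubical realization is a right-angled building, and is CAT(0) \cite{Dav}.

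Let $y\in G$ have finite order. The orbit of a vertex lies in a finite convex subcomplex, so $y$ fixes a point, and hence the smallest vertex of a cube. After conjugating, $y$ preserves some $U_\sigma\Gamma/\Gamma$. Then $y=ug$ with $u\in U_\sigma$, $g\in\Gamma$ and $g\sigma=\sigma$. It acts on $Q^\sigma$ by a permutation of the coordinates followed by a left translation. On each cycle of this permutation, the return map is left multiplication by an element of finite order in $Q$, which must be trivial. So $y$ fixes a point of $Q^\sigma\subset G/\Gamma$. Hence $y$ is conjugate into $\Gamma$, and $y=1$.
\end{proof}

\subsection{The fixed point property}

For an interval $I$, let $G(I)$ be generated by $\Gamma(I)$ and the groups $U_c$ with $c$ strictly inside $c_I$. It is finitely generated, by Lemma~\ref{lem:gamma}(1) applied to $\Gamma(I)$. It is perfect, because $\Gamma(I)$ is generated by a braided Thompson group and by twists that lie in the perfect groups $U_c$. Intervals with disjoint interiors give commuting subgroups. Fix $p$ and $d$.

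\begin{lemma}\label{lem:between2}
If $I\subsetneq I'$ are intervals, there is a $d$-good subgroup $S$ with $G(I)\le S\le G(I')$.
\end{lemma}

\begin{proof}
Put $n=d+2$, and choose $q$ and $P=P(q,n)$ as in Proposition~\ref{prop:wreath} for the group $G(I)$. Choose an interval $I''$ with $I\subsetneq I''\subsetneq I'$, and cut it into $q^n$ intervals, one of which is $I$. Grouping consecutive intervals gives nested intervals $I_v$, indexed by the vertices of the $q$-ary rooted tree of depth $n$. The curves $c_v=c_{I_v}$ form a clique in $\cC$, and lie strictly inside $c_{I'}$.

Identify the discs bounded by the leaf curves with one another, using elements of $F$. If $v$ is not a leaf, the region between $c_v$ and the curves of its children is a disc with $q$ holes. Identify it with a fixed model that has $q$-fold rotational symmetry. Working up the tree, we obtain identifications among all the discs at each depth.

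Let $\rho_v\in\Gamma(I_v)$ rotate the region at $v$ through $2\pi/q$, carry along the discs of the children by these identifications, and taper to the identity in a collar of $c_v$. Then $\rho_v^q=T_{c_v}^{\pm1}$. If $w$ is strictly below $v$, then $\rho_v\rho_w\rho_v^{-1}=\rho_{\rho_v(w)}$. If neither vertex is below the other, then $\rho_v$ and $\rho_w$ commute. Modulo the twists $T_{c_v}$, these are defining relations for $P$.

Let $N$ be generated by the copies of $K_d$ in the groups $U_{c_v}$, for all vertices $v$. These copies commute, so $N$ is $d$-good. It contains all the twists $T_{c_v}$. Let $S\le G(I')$ be generated by $N$, the elements $\rho_v$ and $G(I)$. The $\rho_v$ permute the factors of $N$, and $G(I)$ centralizes them. So $N$ is normal in $S$.

The conjugates of $G(I)$ at different leaves commute. The stabilizer in $P$ of the leaf $I$ is generated by the $\rho_v$ with $v$ not above that leaf, and these centralize $G(I)$. Hence $S/N$ is a quotient of $G(I)\wr P$, which is $d$-good by Corollary~\ref{cor:wreath}. Therefore $S$ is $d$-good.
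\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tf}]
We have seen that $G$ is finitely presented and torsion-free, and that it contains $C$. Let $X$ be a mod-$p$ acyclic $G$-CW-complex of dimension $d$. Choose a power of two $n\ge d+2$, and put $I_j=[(j-1)/n,j/n]$. For an interval $I$, let $I^{(k)}$ be its closed neighbourhood of radius $k/4n^2$ in $[0,1]$.

Let $\emptyset\ne J\subsetneq[n]$ and $k=|J|$. For each component $I$ of $\bigcup_{j\in J}I_j$ we have $I^{(k)}\subsetneq I^{(k+1)}$. So Lemma~\ref{lem:between2} gives a $d$-good subgroup between $G(I^{(k)})$ and $G(I^{(k+1)})$. The intervals $I^{(k+1)}$ are disjoint, so these subgroups commute. Their product $S_J$ is $d$-good, and hence neutral on $X$.

By construction, $S_J\le S_{J'}$ whenever $J\subsetneq J'$. The group $S_{\{j\}}$ contains $G(I_j^{(1)})$, so the groups $S_{\{j\}}$ generate $G$ by Lemma~\ref{lem:gamma}. Lemma~\ref{lem:helly} now shows that $X^G$ is mod-$p$ acyclic.
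\end{proof}

\end{document}
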